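\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\zz}{\mathbb Z}
\newcommand{\qq}{\mathbb Q}
\newcommand{\sP}{\mathcal P}
\newcommand{\sG}{\mathcal G}
\newcommand{\ff}{\mathbf f}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fM}{\mathfrak M}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\qua}[2]{\left[\frac{#1}{#2}\right]}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\begin{center}
{\Large\bf Apollonian Circle Packings: Polynomial Values as Curvatures}

\bigskip
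(Claude. Autonomous unpublished manuscript)

\bigskip
{\bf ABSTRACT}
\end{center}

The curvatures in a primitive integral Apollonian circle packing are restricted by congruences modulo $24$, and by reciprocity laws which exclude certain families $ux^2$ and $ux^4$. It is conjectured that only finitely many other positive integers are missed. We prove that the conjecture holds for almost all values of every quadratic polynomial, and more generally of every polynomial $P=uQ^2+c$. The number of $m\le M$ for which $P(m)$ is an exception is $O(M(\log M)^{-K})$ for every $K$. These sequences are too sparse to be reached by the density one theorem of Bourgain and Kontorovich, and they include those on which the reciprocity obstructions occur. As a consequence, the known list of obstructed families $ux^d$ is complete, for every exponent $d$.

\bigskip
\noindent Keywords: Circle packings, Apollonian circles, local-global principle, reciprocity obstructions

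\section{Introduction}

Consider the Apollonian circle packing generated by four mutually tangent circles of curvatures $-3,5,8,8$. Its curvatures fill the residue classes $0,5,8,12,20,21 \pmod{24}$. Every term of the three sequences
\[
36m^2,\qquad 8m^2,\qquad 36m^2+8
\]
lies in these classes. Haag, Kertzer, Rickards and Stange \cite{HKRS} discovered that no term of the first sequence is a curvature. We shall see that almost every term of the other two is.

Let $\sP$ be any primitive integral Apollonian packing. An integer is {\em admissible} if it is congruent modulo $24$ to a curvature of $\sP$. Graham, Lagarias, Mallows, Wilks and Yan \cite[Theorems 6.1 and 6.2]{GLMWY} proved that there are always congruence restrictions on the curvatures, and that there are none to moduli prime to $30$. Their Strong Density Conjecture, as made precise in \cite{FS}, predicted that all large admissible integers occur. The families found in \cite{HKRS} disprove this. A positive admissible integer which lies in none of those families, and yet is not a curvature, is called {\em sporadic}. The revised conjecture of \cite{HKRS} is that each packing has finitely many sporadic integers.

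The strongest general result in this direction is that of Bourgain and Kontorovich \cite{BK}: for some $\delta_0>0$, only $O(N^{1-\delta_0})$ admissible integers up to $N$ are missed. It gives no information on the values of a nonlinear polynomial, of which there are $O(N^{1/2})$ up to $N$. No improvement of the exponent could do so in general, since many packings miss $\gg N^{1/2}$ admissible integers. In this paper we obtain a density one theorem inside such sparse sets. For every polynomial $P=uQ^2+c$ with rational coefficients, $u>0$ and $Q$ nonconstant, and for every $K$, we show that
\begin{equation}\label{main}
\#\{1\le m\le M : P(m)\text{ is sporadic}\}=O\!\left(\frac{M}{(\log M)^{K}}\right).
\end{equation}
This covers all quadratic polynomials with positive leading coefficient. We do not prove that the exceptions are finite in number.

In \S2 we recall the known obstructions and state the result as Theorem~\ref{thmain}. We deduce that no family $ux^d$ is obstructed beyond those in \cite{HKRS}.

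In \S3 we show that $n$ is a curvature whenever a shift $n+a\epsilon$ is the relative norm of an element of a certain lattice in a biquadratic field. Here $a$ is a curvature and $\epsilon$ is a real quadratic unit. The plan is to choose $a$ and $\epsilon$ so that $P+a\epsilon$ is identically $u$ times a sum of two squares.

In \S4 we produce one curvature in each unobstructed square class. This is the starting point when $c=0$.

In \S5 we construct $a$ and $\epsilon$ so that the norm equation is solvable everywhere locally.

In \S6 we pass to global solutions, by replacing some prime factors of a solution by their conjugates. The quartic obstruction appears here as the one case in which this process can fail. A sieve in \S7 completes the proof, and \S8 lists some open problems.

Earlier work on the set of curvatures includes the following. Fuchs \cite{Fu} showed that the modulus $24$ accounts for all congruence restrictions. Sarnak \cite{Sa} observed that the circles tangent to a given one are described by a shifted binary quadratic form. His observation underlies the positive density theorem of Bourgain and Fuchs \cite{BF}, the theorem of \cite{BK}, and the present paper. Individual quadratic sequences of curvatures already appear in \cite{GLMWY}. For density theorems and reciprocity obstructions in other packings see \cite{FSZ}, \cite{RS}, \cite{SSWWZ}. We also borrow three classical ideas. The identification of $2\times2$ matrices with a biquadratic field is familiar from Gross and Zagier \cite{GZ}. The use of prime factors to move through a class group goes back to Bernays \cite{Be}. Sieving out arithmetic progressions of solutions is the method of Vaughan \cite{Va} for the Erd\H os--Straus equation.

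\paragraph{Notation.} We write $\leg{\cdot}{\cdot}$ for the Jacobi symbol, $\qua{\cdot}{\cdot}$ for the quartic residue symbol of $\zz[i]$, and $(\cdot,\cdot)_p$ for the Hilbert symbol. A {\em proper value} of a binary form over $\zz$ or $\zz_p$ is a value at a primitive vector. For a number field $E$ and a lattice $\fM\subset E$ we put $E_p=E\otimes\qq_p$ and $\fM_p=\fM\otimes\zz_p$. A property holds for {\em almost all} $m$ if, for every $K$, it fails for $O(M(\log M)^{-K})$ positive integers $m\le M$. Implied constants may depend on $\sP$, $P$ and $K$.

\section{Congruence Conditions and Reciprocity Obstructions}

Let $(a_1,a_2,a_3,a_4)$ be the curvatures of four mutually tangent circles of $\sP$, in any order. Put
\[
a=a_1,\qquad A=a_1+a_2,\qquad 2B=a_1+a_2+a_3-a_4,\qquad C=a_1+a_3 .
\]
We call $\ff=(A,B,C;a)\in\zz^4$ a {\em frame} of curvature $a$. Its {\em form} is $f(x,y)=Ax^2+2Bxy+Cy^2$, with matrix $F=\mat ABBC$. The Descartes equation reads $\det F=a^2$, and $f$ is positive definite if $a\neq0$; see \cite[Theorem 4.2]{GLMWY}.

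We quote three facts from \cite{HKRS}.

(1) There is a number $\kappa\in\{1,5,13,17,7,23\}$ such that $n$ is admissible if and only if $n\equiv0,\kappa\pmod3$ and
\[
n\equiv 0,4,\kappa \pmod 8\ \text{ if }\kappa\equiv1\ (\mathrm{mod}\ 4),\qquad
n\equiv 2,3,6,7 \pmod 8\ \text{ if }\kappa\equiv3\ (\mathrm{mod}\ 4).
\]
Each Descartes quadruple in $\sP$ has exactly two odd entries. If $\kappa\equiv3\pmod4$ they are $3$ and $7$ modulo $8$.

(2) The packing has an invariant $\chi_2=\pm1$. If a frame has odd curvature $a>0$, and $\rho$ is a proper value of its form prime to $a$, then $\chi_2=\leg\rho a$ for $a\equiv1\pmod 4$, and $\chi_2=\leg{2\rho}a$ for $a\equiv3\pmod4$.

(3) If $\kappa\in\{1,17\}$ and $\chi_2=1$, there is a second invariant $\chi_4=\pm1$. The form of a frame of odd curvature $a>0$ can be written $|x\mu+y\mu'|^2$ with $\mu,\mu'$ coprime Gaussian integers, and $\chi_4=\qua\lambda a$ for any $\lambda\in\zz\mu+\zz\mu'$ prime to $a$.

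\begin{defi}
A positive integer $n$ is {\em obstructed} if, for some integer $x$, either
\begin{itemize}
\item[(i)] $n=ux^2$ with $u\in\{1,2,3,6\}$ and $\leg u\kappa\ne\chi_2$; or
\item[(ii)] $\kappa\in\{1,17\}$, $\chi_2=1$, and $n=b^2x^4$ with $b\in\{1,2,3,6\}$ and $\leg b\kappa\neq\chi_4$.
\end{itemize}
It is {\em sporadic} if it is admissible, not obstructed, and not a curvature of $\sP$.
\end{defi}

On admissible integers, (i) and (ii) restate the table of obstructions in \cite{HKRS}, where it is proved that obstructed integers are never curvatures. Our main result is the following.

\begin{theorem}\label{thmain}
Let $\sP$ be a primitive integral Apollonian packing. Let $P=uQ^2+c$, where $u,c\in\qq$, $u>0$, and $Q\in\qq[x]$ is nonconstant. Then \eqref{main} holds for every $K>0$.
\end{theorem}

\begin{cor}\label{cor}
{\rm(i)} If $c\ne0$, then for almost all $m$ the number $P(m)$ is a curvature if and only if it is an admissible integer.

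{\rm(ii)} Let $u,d$ be positive integers, and suppose that some positive value of $ux^d$ is admissible and not obstructed. Then infinitely many values of $ux^d$ are curvatures. If $d$ is even, then for almost all $m$ the number $um^d$ is a curvature if and only if it is admissible.
\end{cor}

\begin{proof}
(i) An obstructed value solves one of four Pell equations $uQ(m)^2+c=u'x^2$. This happens for $O(\log M)$ values $m\le M$.

(ii) Let $d$ be even. Obstruction (i) does not depend on $m$, and neither does obstruction (ii) when $4\mid d$. When $d\equiv2\pmod4$, obstruction (ii) affects $O(M^{1/2})$ values $m\le M$. So the theorem applies. For odd $d$, let $ux_0^d>0$ be admissible, and take a prime $\ell\equiv1\pmod{24}$ not dividing $ux_0$. Then apply the even case to $u(x_0\ell)^dx^{2d}$.
\end{proof}

Taking $K>1$ shows that the exceptions also have density zero among prime values of $m$. The proof of Theorem~\ref{thmain} is completed in \S7. We begin with two lemmas on the forms $f$.

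Let $a$ and $n$ be $2$-adic integers in admissible classes modulo $8$, with $a$ odd. We say that $a$ {\em suits} $n$ unless $a\equiv3\pmod4$ and $n\equiv a\pmod8$. By (1), if $a$ suits $n$ then
\begin{equation}\label{suit}
n+a\equiv1\pmod4\qquad\text{or}\qquad n+a\equiv2\pmod 8 .
\end{equation}

\begin{lemma}\label{local}
Let $f$ be the form of a frame of curvature $a$, and let $p$ be an odd prime.
\begin{itemize}
\item[\rm(i)] Over $\zz_p$, the form $f$ is equivalent to $\rho x^2+\rho^{-1}a^2y^2$ with $\rho$ a unit. If $p\nmid a$, every unit is a proper value of $f$.
\item[\rm(ii)] If $a$ is odd and suits $n$, then $n+a$ is a proper value of $f$ over $\zz_2$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) If $p$ divided $A,B,C$, it would divide $a$ and then the whole quadruple. So $f$ takes a unit value $\rho$, and we complete the square. A unimodular binary form over $\zz_p$ represents every unit.

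(ii) Reordering the last three circles replaces $f$ by an equivalent form, so we may assume that $a_2$ is even. Then $A\equiv1\pmod4$, and $f$ is equivalent to $A(x^2+y^2)$ over $\zz_2$. This form properly represents every number satisfying \eqref{suit}.
\end{proof}

In particular, if $p\mid a$ then all unit values of $f$ have the same quadratic character modulo $p$.

\begin{lemma}\label{chi4}
Suppose that $\kappa\in\{1,17\}$ and $\chi_2=1$. Let $f$ be the form of a frame of curvature $q^2$, with $q>0$, and let $q^\circ$ be the odd part of $q$. Then $\chi_4=\leg{\rho}{q^\circ}$ for every value $\rho$ of $f$ prime to $q$.
\end{lemma}

\begin{proof}
It suffices to treat one value $\rho$. If $q$ is odd, then $\chi_4=\qua\lambda q^2=\leg{|\lambda|^2}{q}$ by (3).

If $q$ is even, choose a proper value $\rho>q^2$ prime to $q$. Then $a^*=\rho-q^2\equiv1\pmod8$ is the curvature of a tangent circle (see \S3), whose form also represents $\rho$. So $\chi_4=\qua\lambda{a^*}$ for some $\lambda$ with $|\lambda|^2=\rho$. Quartic reciprocity gives
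\[
\chi_4=\qua{a^*}\lambda=\qua{-q^2}{\lambda}=\leg{2}{\rho}\leg q\rho .
\]
Either $q=2q^\circ$ or $\rho\equiv1\pmod8$. In both cases the right side equals $\leg{q^\circ}\rho=\leg\rho{q^\circ}$.
\end{proof}

\section{Descartes Quadruples and a Norm Equation}

Two operations, written on the right, carry frames of $\sP$ to frames of $\sP$. The first is
\[
\ff\xi=(\xi^TF\xi\,;a),\qquad \xi\in GL(2,\zz).
\]
Indeed, exchanging $a_2$ with $a_3$, exchanging $a_3$ with $a_4$, and replacing $a_4$ by $2(a_1+a_2+a_3)-a_4$ send $(A,B,C)$ to $(C,B,A)$, $(A,A-B,A-2B+C)$ and $(A,-B,C)$. These generate the action of $GL(2,\zz)$. The second operation is the involution exchanging $a_1$ with $a_2$:
\[
\ff\flat=(A,\,B,\,A+C-2a\,;\,A-a).
\]
Thus each proper value $\rho$ of $f$ gives a tangent circle of curvature $\rho-a$. Both operations are automorphisms of $\zz^4$ and preserve $AC-B^2-a^2$.

For a symmetric matrix $G=\mat{s}{r}{r}{s'}$ and a number $t$, define the linear functional
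\[
\Lambda_{G,t}(\ff)=\operatorname{tr}(FG)-ta=sA+2rB+s'C-ta .
\]
Composing with $\xi$ replaces $G$ by $\xi G\xi^T$. Composing with $\flat$ replaces $(s,r,s';t)$ by $(s+s'-t,r,s';2s'-t)$. Both preserve the relation $4\det G=t^2-1$.

Let $\gamma=\mat1021$. For $\sigma\in SL(2,\zz)$ with second row $(x',y')$, put
\[
W_\sigma=\flat\,\sigma\,\flat\,\gamma\,\flat,\qquad \tau=4h(x',y')-3,\qquad\text{where } h(x,y)=x^2+xy+y^2 .
\]
The curvature of a frame is the functional $(0,0,0;-1)$. Composing with the last three letters of $W_\sigma$ turns it successively into $(1,0,0;1)$, $(1,2,4;1)$ and $(4,2,4;7)$. After two more steps we find that the curvature of $\ff W_\sigma$ is $\Lambda_{G,t}(\ff)$, where $G$ depends only on $\sigma$, and
\begin{equation}\label{G}
t=2\tau-1,\qquad \det G=\tau(\tau-1),\qquad s'=\tau+3 .
\end{equation}
If $\sigma\equiv I\pmod N$, then
\begin{equation}\label{cong}
\ff W_\sigma\equiv\ff\gamma\flat,\qquad G\equiv\mat1224,\qquad t\equiv1\pmod N .
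\end{equation}

Now fix $\ff$ and $\sigma$ with $a>0$ and $\tau>1$. Then $G$ is positive definite; write $g$ for the corresponding binary form. Put
\[
\Delta=\sqrt{\tau(\tau-1)},\qquad k=\qq(\Delta),\qquad E=k(i),\qquad \epsilon=t+2\Delta .
\]
The field $k$ is real quadratic, and $\epsilon$ has norm $1$. A bar denotes complex conjugation on $E$. Let
\[
z=\frac{B+ia}{A},\qquad w=\frac{r-i\Delta}{s},\qquad \fa=\zz+\zz z,\qquad \fb=\zz+\zz w,\qquad \fM=\fa\fb .
\]
Then $f(x,y)=A|x+yz|^2$ and $g(x,y)=s|x+yw|^2$. The map $\phi(\xi)=(1,z)\,\xi\,(1,w)^T$ is a linear isomorphism from $M_2(\qq)$ to $E$, and it carries $M_2(\zz)$ onto $\fM$.

\begin{lemma}\label{norm}
Let $n\in\qq$ and $x=\phi(\xi)$. Then
\begin{equation}\label{normeq}
As\,x\bar x=n+a\epsilon
\end{equation}
if and only if $\det\xi=1$ and $\Lambda_{G,t}(\ff\xi)=n$. The same holds over $\qq_p$. In particular, if \eqref{normeq} has a solution $x\in\fM$, then $n$ is the curvature of the frame $\ff\xi W_\sigma$ of $\sP$.
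\end{lemma}

\begin{proof}
With $J=\mat0{-1}10$ we have $A(1,z)^T(1,\bar z)=F+iaJ$ and $s(1,w)^T(1,\bar w)=G-i\Delta J$. Hence $As\,x\bar x$ is the sum of the products of corresponding entries of $\xi^T(F+iaJ)\xi$ and $G-i\Delta J$. Since $\xi^TJ\xi=(\det\xi)J$, this gives
\[
As\,x\bar x=\operatorname{tr}(\xi^TF\xi G)+2a\Delta\det\xi .
\]
Now compare the coefficients of $1$ and $\Delta$.
\end{proof}

For example, the packing $(-1,2,2,3)$ has the frame $(1,0,4;2)$. For $\tau=4$ we have $\epsilon=7+4\sqrt3$, and
\[
(m^2+5)+2\epsilon=m^2+(4+\sqrt3)^2 .
\]
The curvatures $6,14,30,54,\ldots$ of that packing, which are the values of $m^2+5$ at odd $m$, arise from this identity. In \S5 we construct such identities in general.

\section{Curvatures in a Given Square Class}

We need to find points on quadrics at which certain pairs of coordinates are coprime. For this we use a theorem of Cao and Huang \cite{CH}.

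\begin{theorem}[Cao and Huang]\label{CH}
Let $V$ be a nondegenerate indefinite quadratic form over $\qq$ in at least three variables. Let $Y$ be either the group $\operatorname{Spin}(V)$ or, if there are at least four variables, a quadric $V=v_0$ with $v_0\in\qq^\times$. If $Z\subset Y$ is closed of codimension at least two, then the rational points of $Y\setminus Z$ are dense in its points over the finite adeles.
\end{theorem}

\begin{theorem}\label{seed}
Let $u$ be a positive squarefree integer such that $uv_0^2$ is admissible for some integer $v_0$. If $u\mid6$, assume that $\leg u\kappa=\chi_2$. Then $\sP$ has a curvature $uv^2>0$. We may take $v$ prime to any given finite set of primes $p\ge5$.
\end{theorem}

\begin{proof}
By the theorem of \cite{BK} quoted in \S1, every reduced residue class consisting of admissible integers contains infinitely many prime curvatures. We choose a large prime curvature $\ell$ which suits $uv_0^2$, and whose form $f$ satisfies
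\begin{equation}\label{genus}
\leg\rho\ell=\leg u\ell\qquad\text{for the values $\rho$ of $f$ prime to $\ell$}.
\end{equation}
If $u\mid 6$, any $\ell\equiv\kappa\pmod{24}$ will do. Indeed $\kappa\not\equiv 3$ and $uv_0^2\not\equiv7\pmod8$, and both sides of \eqref{genus} equal $\chi_2$. If $u\nmid6$, first fix an admissible reduced class of $\ell$ modulo $24$ which suits $uv_0^2$. By (2) this determines the left side of \eqref{genus}. We then adjust the right side using a prime factor $p\geq5$ of $u$.

It suffices to find integers $x,y,v$ with $\gcd(x,y)=1$ and $v\ne0$ such that
\[
V(x,y,v):=f(x,y)-uv^2=\ell .
\]
Let $\Omega_p$ be the set of solutions in $\zz_p$ with $(x,y)$ primitive, and with $v$ a unit if $p$ is one of the given primes. These sets are nonempty by Lemma~\ref{local}. For $p=2$ take $v=v_0$. For odd $p\ne\ell$ take $v$ with $\ell+uv^2$ a unit. For $p=\ell$, condition \eqref{genus} shows that $V$ splits off a unimodular hyperbolic plane $\rho x^2-uv^2$, and this represents $\ell$. Note that every solution in $\zz_\ell$ lies in $\Omega_\ell$ and has $v$ a unit.

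By the Hasse--Minkowski theorem there is a rational solution $\mathbf x$. Its first two coordinates are not both zero, so it lies in $\Omega_p$ for all but finitely many $p$. Choose $g_p\in SO(V)(\qq_p)$ with $g_p\mathbf x\in\Omega_p$, taking $g_p=1$ for all but finitely many $p$. Let $\theta_p$ be the spinor norm of $g_p$.

We may multiply $g_\ell$ on the left by an integral rotation of the hyperbolic plane whose spinor norm is a nonsquare unit. This changes the sign of $(\theta_\ell,u\ell)_\ell$. So we may assume that $\prod_p(\theta_p,u\ell)_p=1$. There is then $\theta\in\qq^\times$ with $(\theta,u\ell)_p=(\theta_p,u\ell)_p$ for all $p$. As $V$ is indefinite, $\theta$ is the spinor norm of some $g\in SO(V)(\qq)$ \cite[101:8]{OM}.

The orthogonal complement of $\mathbf x$ has determinant $-u\ell$ modulo squares. Hence the spinor norms of the stabilizer of $\mathbf x$ in $SO(V)(\qq_p)$ are the local norms from $\qq(\sqrt{u\ell})$. Multiplying $g_p$ on the right by an element of this stabilizer, we arrange that $g_pg^{-1}$ has trivial spinor norm. So the $\operatorname{Spin}(V)(\qq_p)$-orbit of the rational point $g\mathbf x$ meets $\Omega_p$ for every $p$.

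Let $Z\subset\operatorname{Spin}(V)$ consist of the elements which carry $g\mathbf x$ into the finite set $x=y=0$ of the quadric. It has codimension two. Theorem~\ref{CH} now gives a rational point lying in every $\Omega_p$.
\end{proof}

\section{Polynomial Values in a Packing: Local Conditions}

From now on $P=uQ^2+c$ is fixed, and $Q$ has positive leading coefficient. Let
\[
X=\{m_0\in\widehat\zz : P(m_0)\text{ lies in $\widehat\zz$ and is in an admissible class modulo }24\}.
\]
This set is compact and open, and we may assume that it is nonempty. If $c=0$, we rescale $Q$ so that $u$ is a squarefree integer. If $Q$ is a constant times a square, we write
\[
Q=bR^2,\qquad R\in\qq[x],\quad b\text{ a positive squarefree integer}.
\]
We call the case in which $c=0$, $u=1$, $Q=bR^2$ and $\kappa\in\{1,17\}$ the {\em quartic case}.

Theorem~\ref{thmain} is trivial if all positive integer values of $P$ are obstructed. So when $c=0$ we may assume that $u$ satisfies the hypotheses of Theorem~\ref{seed}. In the quartic case this forces $\chi_2=1$, and we may also assume that $\leg b\kappa=\chi_4$ if $b\mid6$.

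Fix a frame $\ff'$ of curvature $a'>0$, with form $f'$, as follows. If $c\ne0$, let $a'$ be even. If $c=0$, let $a'=uv^2$ be given by Theorem~\ref{seed}. In the quartic case take $v$ prime to every prime factor $p\ge5$ of $b$.

Let $S_0$ be a finite set of primes, containing $2,3,7$, outside which $Q$ is integral and $u$ and $a'$ are units. We also require $c$ (if nonzero) and $b$ (if defined) to be units outside $S_0$. Let $D$ be a power of $\prod_{p\in S_0}p$, and put
\[
e=D^2/u,\qquad \omega=1-ce,\qquad S=S_0\cup\{p: p\mid\omega\}.
\]
We fix $D$ so large that $e$ and $ce$ are integers divisible by $p^{10}$ for all $p\in S_0$, and so that $\omega(c+a')\neq2a'$.

We look for pairs $(\ff,\sigma)$ whose parameters $a$ and $\tau$ are related by
\begin{equation}\label{atau}
a=a(\tau):=\frac{\omega(\omega\tau-1)}{e}.
\end{equation}
For such a pair define
\begin{equation}\label{eta}
\eta=\frac{\omega\tau-1+\omega\Delta}{D}=\frac{e}{D\omega}\,a+\frac\omega D\,\Delta,\qquad H(x)=Q(x)+i\eta .
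\end{equation}
Direct expansion gives $u\eta^2=c+a\epsilon$. Therefore
\begin{equation}\label{ident}
P(m)+a\epsilon=u\,H(m)\overline{H(m)}
\end{equation}
for $m$ in $\qq$ or $\qq_p$. The norm of $\eta$ from $k$ to $\qq$ is
\begin{equation}\label{Neta}
N\eta=\frac{1+\omega(\omega-2)\tau}{D^2},\qquad\text{which equals } -a/u\ \text{ if } c=0 .
\end{equation}

In the next lemma, ``thin'' has the meaning it has in Hilbert's irreducibility theorem.

\begin{lemma}\label{construct}
Let $m_0\in X$, and let $\Theta\subset\qq$ be a thin set. There is a pair $(\ff,\sigma)$ with $\tau>1$, $\tau\notin\Theta$ and $a=a(\tau)>0$ which has the following properties.
\begin{itemize}
\item[\rm(i)] For $p\in S_0$ we have $p\nmid a$ and $\sigma\equiv I\pmod{p^5}$. In the quartic case, $\leg ba=\chi_4$.
\item[\rm(ii)] If $c\ne0$, there is an odd prime $p\nmid a$ at which $N\eta$ has valuation $1$.
\item[\rm(iii)] For every prime $p$ there is $y_p\in E_p$ with $As\,y_p\bar y_p=u$ and $y_pH(m_0)\in\fM_p$.
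\end{itemize}
\end{lemma}

\begin{proof}
When working at a prime $p$, we write $n\in\zz_p$ for the $p$-component of $P(m_0)$. We shall take $a=f'(x,y)-a'$ and $\tau=4h(x',y')-3$. Then \eqref{atau} becomes
\begin{equation}\label{quadric}
4\omega^2h(x',y')-e\,f'(x,y)=3\omega^2+\omega-ea' .
\end{equation}
The left side is nondegenerate and indefinite. The right side is $4$ modulo $8$, so it is nonzero. We first specify solutions in each $\zz_p$ with both $(x,y)$ and $(x',y')$ primitive. The resulting values of $a$ and $\tau$ are denoted $a_p$ and $\tau_p$.

\medskip\noindent{\em Primes $p\in S_0$.} We choose a unit $a_p$ such that $a_p+a'$ is a proper value of $f'$. We require that $n+a_p$ be a unit if $p$ is odd, and that $a_p$ suit $n$ if $p=2$.

For $p=2$, take an odd entry among the last three of the quadruple of $\ff'$. If $a'$ is even there are two such entries, and one of them suits $n$. If $a'$ is odd then $c=0$, so $n$ is even or $n\equiv a'\pmod8$. The other odd entry then suits $n$, by (1).

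For $p=3$, take one of the same three entries that is prime to $3$. Such an entry exists by primitivity, and then $n+a_p\equiv\kappa$ or $2\kappa\pmod3$.

For $p\ge5$ we use Lemma~\ref{local}(i). If $p\nmid a'$, any $a_p\not\equiv0,-n,-a'\pmod p$ will do. If $p\mid a'$, there are $(p-1)/2\geq2$ available unit classes, and we avoid $-n$.

In the quartic case, suppose that a prime $p\ge5$ divides $b$. Then $p\mid n$ and $p\nmid a'$, so $\leg{a_p}p$ can be given either sign. We choose it so that the product of $\leg{a_p}{p}$ over the odd primes dividing $b$ is $\chi_4$.

In all cases $\tau_p=(\omega+ea_p)/\omega^2\equiv1\pmod{p^{10}}$. So we may take $x'=0$ and $y'=\sqrt{(\tau_p+3)/4}\equiv1\pmod{p^5}$.

\medskip\noindent{\em Primes $p\notin S_0$.} Here $h$ and $f'$ represent every unit. So any $\tau_p\in\zz_p$ for which $\tau_p+3$ and $a(\tau_p)+a'$ are units comes from a solution of the required kind.

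If $p\mid\omega$, choose $\tau_p\equiv1/2\pmod p$ such that $n^2+2tan+a^2\neq0$, where $t=2\tau_p-1$ and $a=a(\tau_p)$. This is possible because the expression is a nonzero polynomial in $\tau_p$: it equals $n^2$ at $\tau_p=1/\omega$, and it equals $a^2$ if $n=0$. The two unit conditions hold since $p\ne7$ and $p\mid a(\tau_p)$.

If $p\notin S$, the unit conditions exclude at most two classes of $\tau_p$ modulo $p$. We use this freedom at finitely many large primes. First enlarge $\Theta$ by the finitely many positive integers $\tau$ with $\tau=1$ or $a(\tau)\le0$. A thin set is a finite union of sets, each of which misses $\gg p$ residue classes modulo $p$ for infinitely many $p$ \cite[\S3.6]{Se}. So conditions at finitely many primes force $\tau\notin\Theta$.

If $c\neq0$, let $\tau_0=1/(\omega(2-\omega))$ be the zero of \eqref{Neta}. The rational numbers $\tau_0+3$, $a(\tau_0)=-c\omega/(2-\omega)$ and $a(\tau_0)+a'$ are nonzero, the last by the choice of $D$. At one more large prime we take $\tau_p=\tau_0+p$. This will give (ii).

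\medskip\noindent{\em The global choice.} The subset of \eqref{quadric} on which $x=y=0$ or $x'=y'=0$ has codimension two. By Theorem~\ref{CH} there is an integer solution, with both pairs coprime, as close as we please to the chosen solutions at finitely many primes. Complete $(x',y')$ to a matrix $\sigma\in SL(2,\zz)$ with $\sigma\equiv I$ modulo $\prod_{p\in S_0}p^5$. Let $\ff=\ff'\xi'\flat$, where $\xi'\in SL(2,\zz)$ has first column $(x,y)^T$. This frame has curvature $a=a(\tau)$, and
\[
A=a+a' .
\]
In the quartic case $a\equiv\kappa\pmod{24}$, so $\leg ba$ is the product of $\leg ap$ over the odd primes dividing $b$. If $b\nmid6$, this is $\chi_4$ by construction. If $b\mid6$, it is $\leg b\kappa=\chi_4$ by assumption. This proves (i) and (ii).

\medskip\noindent{\em Proof of {\rm(iii)} for $p\in S$.} The element $n+a\epsilon$ of $k\otimes\qq_p$ has norm $(n+a)^2+2(t-1)an$. This is nonzero, by the choice of $\tau_p$ if $p\mid\omega$, and because $p^2\nmid n+a$ and $p^5\mid t-1$ if $p\in S_0$. So $H(m_0)$ is invertible in $E_p$, by \eqref{ident}. By Lemma~\ref{norm} it is enough to find $\xi\in SL(2,\zz_p)$ with $\Lambda_{G,t}(\ff\xi)=n$, and to put $y_p=\phi(\xi)/H(m_0)$.

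Let $p\in S_0$. By Lemma~\ref{local} there is $\xi_0\in SL(2,\zz_p)$ on whose first column $f$ takes the value $n+a$. Put $\xi=\xi_0\mat\lambda00{1/\lambda}\gamma^{-1}$. By \eqref{cong},
\[
\Lambda_{G,t}(\ff\xi)-n=(\lambda^2-1)(n+a)+p^5\Psi(\lambda),\qquad\Psi\in\zz_p[\lambda,\lambda^{-1}].
\]
At $\lambda=1$ this has valuation at least $5$, and its derivative has valuation at most $2$. Hensel's lemma gives a unit root $\lambda$.

Let $p\mid\omega$. Then $\det G\equiv-1/4\pmod p$, so $g$ is hyperbolic. There is $\xi_1\in SL(2,\zz_p)$ with $\xi_1G\xi_1^T=\mat0{r_1}{r_1}0$, where $r_1$ is a unit. For $\xi=\mat1j01\xi_1$ we get $\Lambda_{G,t}(\ff\xi)=2r_1(B+jA)-ta$. Since $A=a+a'$ is a unit, this takes every value in $\zz_p$.

\medskip\noindent{\em Proof of {\rm(iii)} for $p\notin S$.} We claim that $f$ and $g$ have unit values whose product is $u$. Both forms have a unit value, by Lemma~\ref{local} and \eqref{G}. So the claim is clear if one of them is unimodular. Otherwise $p$ divides $a$ and $\tau(\tau-1)$. Then \eqref{atau} gives $\omega\tau\equiv1$, hence $\tau\equiv\omega\equiv1\pmod p$, and this forces $c=0$. Now the values $A$ of $f$ and $\tau+3$ of $g$ have product congruent to $4a'=u(2v)^2$ modulo $p$. Rescaling one vector proves the claim.

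Thus there are $\alpha\in\fa_p$ and $\beta\in\fb_p$ with $As\,\alpha\bar\alpha\beta\bar\beta=u$. Put $y_p=\alpha\beta$. From $Az^2=2Bz-C$ we see that $\fa$ is stable under multiplication by $ia$. In the same way $\fb$ is stable under $i\Delta$. By \eqref{eta} we have $H(m_0)\in\zz_p[ia,i\Delta]$, and so $y_pH(m_0)\in\fM_p$.
\end{proof}

\section{Polynomial Values in a Packing: Class Groups}

We first choose the thin set $\Theta$.

\begin{lemma}\label{hilbert}
For $\tau$ outside a thin set, the polynomial $H$ is irreducible over $E$, and the field $L=E(\theta)$ generated by a root $\theta$ has the following property. If $E\subsetneq E'\subseteq L$ and $E'/k$ is Galois, then $Q$ has the form $bR^2$, and $E'=E(\sqrt{-i\eta/b})$.
\end{lemma}

\begin{proof}
Outside a thin set, specialization preserves the Galois group of the normal closure of $L/\qq(\tau)$, by Hilbert's irreducibility theorem. So we may treat $\tau$ as an indeterminate. We have $2t=\epsilon+\epsilon^{-1}$ and $2D\eta=\omega\epsilon+\omega-2$. Hence $k=\qq(\eta)$, the polynomial $H$ is irreducible, and $L=\qq(i)(\theta)$ with $\eta=iQ(\theta)$.

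The extension $L/E$ is totally ramified over $\eta=\infty$, with residue field $\qq(i)$. So $E'/E$ is cyclic, of a degree $d$ for which $\qq(i)$ contains the $d$-th roots of unity. Thus $d=2$ or $4$. As $E'$ has genus zero, there is exactly one other branch point $\eta_0$, and it is totally ramified. It is rational, because $E'/k$ is Galois. Kummer theory now gives
\[
Q+i\eta_0=b_1R_1^d,\qquad E'=E(R_1(\theta)),
\]
where $R_1\in\qq(i)[x]$ is monic and $b_1$ is the leading coefficient of $Q$.

The difference $R_1^d-\bar R_1^d$ is the constant $2i\eta_0/b_1$. Factoring it shows that $\eta_0=0$ and $R_1\in\qq[x]$. So $E'$ is generated by a $d$-th root of $-i\eta/b_1$. Being Galois over $k$, it also contains a $d$-th root of $i\eta/b_1$, and hence one of $-1$. The constant field of $L$ is $\qq(i)$, so $d=2$.
\end{proof}

Fix $m_0\in X$. Let $(\ff,\sigma)$ be given by Lemma~\ref{construct}, with $\tau$ outside the thin set of Lemma~\ref{hilbert}. The positive number $u/(As)$ is everywhere a local norm from $E$ to $k$. By Hasse's norm theorem there is $y\in E$ with $As\,y\bar y=u$. Let $\Sigma\supseteq S$ be a finite set of primes outside which $a,A,s,\Delta,\eta$ and $y$ are units. For $p\notin\Sigma$ the lattice $\fM_p$ is the maximal order of $E_p$.

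Let $T$ be the group of finite ideles $\zeta$ of $E$ with $\zeta\bar\zeta=1$. Let $U\subset T$ be the open subgroup stabilizing every $\fM_p$, and put
\[
\sG=T/(T\cap E^\times)U,\qquad \psi(d)=[d/\bar d]\in\sG
\]
for a finite idele $d$ of $E$. The homomorphism $\psi$ is onto, by Hilbert's Theorem 90. Its kernel is open and contains $E^\times$, so $\sG$ is finite. Units outside $\Sigma$ lie in the kernel, so $\psi$ is also defined on ideals prime to $\Sigma$.

The class we have to reach is that of the element $\zeta\in T$ given by
\[
\zeta_p=y_p/y\quad(p\in\Sigma),\qquad \zeta_p=1\quad(p\notin\Sigma).
\]
Call $q\in\qq$ {\em near} if it is integral outside $\Sigma$ and $y_p(q+i\eta)\in\fM_p$ for all $p\in\Sigma$. The second condition holds whenever $q$ is close enough to $Q(m_0)$ at the primes of $\Sigma$.

\begin{lemma}\label{flip}
Let $\fd$ be an integral ideal of $E$, prime to $\Sigma$, with $\psi(\fd)=[\zeta]$. There is $y_\fd\in E$, generating $\bar\fd/\fd$ outside $\Sigma$, such that $As\,y_\fd\bar y_\fd=u$ and the following holds. If $q$ is near and $\fd$ divides $q+i\eta$, then $y_\fd(q+i\eta)\in\fM$, and $uq^2+c$ is a curvature of $\sP$.
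\end{lemma}

\begin{proof}
Let $d$ be an idele generating $\fd$, with components $1$ above $\Sigma$. By hypothesis there is $\rho\in T\cap E^\times$ lying in $\zeta(\bar d/d)U$. Put $y_\fd=\rho y$ and $x=y_\fd(q+i\eta)$. For $p\in\Sigma$, the element $x$ differs from $y_p(q+i\eta)$ by a factor stabilizing $\fM_p$. For $p\notin\Sigma$ it is integral, because $\fd$ divides $q+i\eta$. So $x\in\fM$. Finally $As\,x\bar x=uq^2+c+a\epsilon$, and Lemma~\ref{norm} applies.
\end{proof}

The prime divisors of $H(m)$ that we use will be norms from $L$. So let $\sG_0\subseteq\sG$ be the image under $\psi$ of the norms of the finite ideles of $L$.

\begin{lemma}\label{reach}
The class $[\zeta]$ lies in $\sG_0$.
\end{lemma}

\begin{proof}
Let $E_\psi/E$ be the class field belonging to $\psi$, and let $E'=L\cap E_\psi$. By class field theory, $\sG/\sG_0\cong\operatorname{Gal}(E'/E)$. Since $\psi(\bar d)=\psi(d)^{-1}$, every field between $E$ and $E_\psi$ is Galois over $k$. If $E'=E$ there is nothing to prove; this is always the case for quadratic $P$.

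Otherwise Lemma~\ref{hilbert} gives $Q=bR^2$ and $E'=E(\sqrt{-i\eta/b})$. The quadratic idele class character $\chi$ of $E'/E$ then factors through $\psi$, and $\sG_0$ is its kernel.

\medskip\noindent{\bf Claim.} {\em This can happen only in the quartic case.}

\medskip
Let $p\nmid a$. Then $\fM_p$ is a $\zz_p[i]$-module. So $\psi(\lambda)=1$, and hence $\chi(\lambda)=1$, for every invertible $\lambda\in\qq(i)\otimes\qq_p$ such that $\lambda/\bar\lambda$ is a unit. The norm of $-i\eta/b$ from $E$ to $\qq(i)$ is $N\eta$ times a square. Applying the projection formula for Hilbert symbols twice, we obtain
\begin{equation}\label{hs}
1=\chi(\lambda)=(\lambda\bar\lambda,N\eta)_p .
\end{equation}
For odd $p$ we may take $\lambda$ to be a unit whose norm is a nonresidue. So $N\eta$ has even valuation at every odd $p\nmid a$. By Lemma~\ref{construct}(ii) this gives $c=0$. Then $N\eta=-a/u$ with $a$ prime to $2u$, and so $u=1$ or $2$.

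Now take $p=2$. The choice $\lambda=2+i$ in \eqref{hs} rules out $u=2$. The choice $\lambda=1+i$ then gives $a\equiv\pm1\pmod8$. Since some square is admissible, we have $\kappa\equiv1\pmod4$ and $a\equiv\kappa\pmod8$. Hence $\kappa\in\{1,17\}$, which proves the claim.

\medskip
In the quartic case we evaluate $\chi$ on $[\zeta]$ by computing $\chi_4$ at a suitable circle. Since $P(m_0)\in\widehat\zz$ and $b$ is squarefree, we have $R(m_0)\in\widehat\zz$. Choose a positive integer $j$ so close to $R(m_0)$ that $bj^2$ is near. Choose a prime ideal $\fL$ of $E$ with $\psi(\fL)=[\zeta]$, lying over a completely split prime $\ell\notin\Sigma$ with $\ell\nmid j$. We must show that $\chi(\fL)=1$.

By Dirichlet's theorem there is a prime $q_1$, congruent to $1$ modulo $8\prod_{p\in\Sigma}p$, such that $q=bj^2q_1$ is near and $q\equiv-i\eta\pmod\fL$. Then
\begin{equation}\label{chiL}
\chi(\fL)=\leg{q_1}\ell=\leg\ell{q_1}.
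\end{equation}
For $v\in\qq$ put
\[
\xi(v)=\phi^{-1}\bigl(y_\fL(v+i\eta)\bigr),\qquad \ff_v=\ff\,\xi(v)\,W_\sigma\in\qq^4,
\]
and let $f_v$ be the binary form of $\ff_v$. By Lemma~\ref{norm}, $\det\xi(v)=1$ and the last coordinate of $\ff_v$ is $v^2$. The coordinates of $\ff_v$ are polynomials in $v$ whose coefficients are integral outside $\Sigma\cup\{\ell\}$. By Lemma~\ref{flip}, $\ff_q$ is a frame of $\sP$ of curvature $q^2$. Let $\rho$ be a value of $f_q$ prime to $q$. We compute its quadratic character at the odd primes dividing $bq_1$.

If $p\mid b$ is odd, then \eqref{cong} shows that the first coefficient of $f_q$ is congruent to $q^2+a\equiv a\pmod p$. Hence $\leg\rho p=\leg ap$.

Modulo $q_1$ we have $f_q\equiv f_0$. The form $f_0$ has determinant zero, so it is a rational number $\rho_0$ times the square of a primitive integral linear form. Since $W_\sigma$ is an automorphism of $\zz^4$, the valuation of $\rho_0$ at any prime is the least valuation of a coordinate of $\ff\xi(0)$. Outside $\Sigma\cup\{\ell\}$ this is zero, because $a$ is a unit there.

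To find the valuation at $\ell$, identify $E_\fL$ with $\qq_\ell$. Let $x=i\eta y_\fL=\phi(\xi(0))$. It has valuation $-1$ at $\fL$, valuation $1$ at $\bar\fL$, and valuation $0$ at the other two primes over $\ell$. Let $*$ be the nontrivial automorphism of $E$ fixing $i\Delta$. The vectors $(1,w)^T$ and $(1,\bar w)^T$ form a basis of $\zz_\ell^2$, and on them the form of $\ff\xi(0)$ takes the values $Axx^*$ and $A\bar x\bar x^*$. These have valuations $-1$ and $1$. The determinant of the form is a unit, so its middle coefficient in this basis is integral. Hence $\rho_0$ has valuation $-1$ at $\ell$.

Since $-1$ and all primes of $\Sigma$ are squares modulo $q_1$, we conclude that $\leg\rho{q_1}=\leg\ell{q_1}$. Lemma~\ref{chi4} and \eqref{chiL} now give
\[
\chi_4=\leg\ell{q_1}\prod_{p\mid b,\ p\text{ odd}}\leg ap=\chi(\fL)\leg ba .
\]
By Lemma~\ref{construct}(i) we have $\leg ba=\chi_4$. So $\chi(\fL)=1$, as required.
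\end{proof}

\section{Polynomial Values in a Packing: Density}

\begin{proof}[Proof of Theorem~\ref{thmain}]
Call an integer $m\in X$ {\em bad} if $P(m)$ is not a curvature. Since $X$ is compact, it is enough to show that every $m_0\in X$ has a neighborhood containing $O(M(\log M)^{-K})$ bad integers $1\le m\le M$.

First consider one pair $(\ff,\sigma)$ as in \S6. Restrict $m$ to a neighborhood of $m_0$ in which $Q(m)$ is near. A root $\theta$ of $H$ satisfies $P(\theta)=-a\epsilon$ and $Q(\theta)=-i\eta$. So $L=\qq(\theta)$. Comparing degrees, we see that
\[
\Phi=P^2+2taP+a^2
\]
is a constant multiple of the minimal polynomial of $\theta$.

Discard finitely many primes, including those of $\Sigma$. For the remaining primes $\ell$, the roots $\nu$ of $\Phi$ modulo $\ell$ correspond to the prime ideals $\mathfrak P$ of $L$ of norm $\ell$, by the rule $\theta\equiv\nu\pmod{\mathfrak P}$. If $m\equiv\nu\pmod\ell$, then the prime ideal $N_{L/E}\mathfrak P$ divides $H(m)$. Give the class $\nu\bmod\ell$ the {\em label} $\psi(N_{L/E}\mathfrak P)\in\sG_0$. By the equidistribution of prime ideals in the ray classes of $L$, each $g\in\sG_0$ satisfies
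\begin{equation}\label{mertens}
\sum_{\ell\le\sqrt M}\ \sum_{\nu\text{ with label }g}\frac1\ell=\frac{\log\log M}{|\sG_0|}+O(1).
\end{equation}

Given $m$, consider the labels of all the classes that contain $m$. Let $\mathcal H$ be the subgroup generated by those labels which occur at least $|\sG_0|$ times. Every element of $\mathcal H$ equals $\psi(\fd)$ for some ideal $\fd$ dividing $H(m)$ and prime to $\Sigma$. If $m$ is bad, Lemmas~\ref{flip} and~\ref{reach} show that $\mathcal H\neq\sG_0$. So for each bad $m$ there is a proper subgroup $\mathcal H$ of $\sG_0$ such that $m$ lies in fewer than $|\sG_0|^2$ classes with labels outside $\mathcal H$.

Now let $J\geq4K$ be an integer. Finite sets are thin, so Lemma~\ref{construct} provides $J$ such pairs for the same $m_0$, with distinct values of $a$. Their polynomials $\Phi$ are pairwise coprime, since a root $\theta$ determines $a^2$ as the norm of the quadratic irrational $P(\theta)$. After discarding finitely many more primes, they have no common roots modulo $\ell$. Restrict $m$ to the intersection of the $J$ neighborhoods, and let $K_0$ be the sum of the $J$ numbers $|\sG_0|^2$.

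Fix a proper subgroup $\mathcal H$ for each pair; there are finitely many ways to do so. Let $\mathcal R_\ell$ be the set of classes modulo $\ell$ whose label, for one of the pairs, lies outside the chosen subgroup. The sets $\mathcal R_\ell$ have bounded size. A proper subgroup has index at least two, so \eqref{mertens} gives
\[
\sum_{\ell\le\sqrt M}\frac{|\mathcal R_\ell|}\ell\ge\frac J2\log\log M-O(1).
\]
It remains to count the $m\le M$ which lie in $\mathcal R_\ell$ for fewer than $K_0$ primes $\ell$.

Divide the primes $\ell\le\sqrt M$ into $2K_0$ blocks, each contributing at least $\frac J{4K_0}\log\log M-O(1)$ to this sum. For each such $m$ there are $K_0$ blocks throughout which $m$ avoids $\mathcal R_\ell$. For a given choice of these blocks, the upper bound sieve \cite[Theorem 2.2]{HR} bounds the number of $m\le M$ by
\[
O\Bigl(M\prod_\ell\Bigl(1-\frac{|\mathcal R_\ell|}\ell\Bigr)\Bigr)=O\bigl(M(\log M)^{-J/4}\bigr),
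\]
where $\ell$ runs over the chosen blocks. The number of choices does not depend on $M$, and $J/4\ge K$. This completes the proof.
\end{proof}

\paragraph{Remark.} Each integer $m$ for which the proof represents $P(m)$ lies in a whole arithmetic progression of such integers, determined by $\fd$ and the neighborhood of $m_0$. So in the unobstructed cases, finitely many progressions on which {\em every} value of $P$ is a curvature cover as large a proportion of the admissible $m$ as we please.

\section{Open questions}

We close with three problems that the method leaves open.

(1) Does a quadratic polynomial take only finitely many sporadic values? This would follow from the conjecture of \cite{HKRS}. Our argument needs one of the numbers $\Phi(m)$ to have many prime factors, and it does not give even a bound $O(M^{1-\delta})$.

(2) Does Theorem~\ref{thmain} hold for every polynomial? The identity \eqref{ident} has no analogue in odd degree. For cubes, Corollary~\ref{cor} gives infinitely many curvatures, but not a positive proportion.

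(3) The packings of \cite{RS} and \cite{SSWWZ} also carry shifted binary forms and quadratic obstructions. Are those obstructions the only ones along quadratic polynomials?

\end{document}
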